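\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\title{Degenerate minima in generic families\\ and the heat kernel of a generic metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\R{{\mathbb R}}
\def\fm{{\mathfrak m}}
\def\cA{{\mathcal A}}
\def\cG{{\mathcal G}}
\def\cN{{\mathcal N}}
\def\cP{{\mathcal P}}
\def\vol{\mathop{\rm vol}\nolimits}
\let\e\varepsilon

\begin{document}

\maketitle

\begin{abstract}
The heat kernel of a closed Riemannian $n$-manifold is at most $Ct^{-n+1/2}e^{-d^2/4t}$ for small~$t$, and the round sphere attains this order. We prove that for a generic metric the optimal exponent is $n/2+(12n)^{1/3}/4+O(1)$ instead of $n-1/2$. For all large~$n$ it is exactly $n/2+r/4$, where $r$ is the largest integer with $r(r+1)(r+5)\le12n$. This is deduced from the computation of the maximal singularity index of Laplace integrals in generic families with many parameters. The estimates are uniform in the parameters, and the proof uses no classification of singularities.
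\end{abstract}

\section{Introduction}

The singularity index measures the degeneracy of a minimum point. If a function $f\ge0$ of $n$ variables has a nondegenerate zero, then the Laplace integral $\int e^{-\tau f}$ over a neighborhood of this zero has order~$\tau^{-n/2}$. At a degenerate minimum the order becomes $\tau^{-n/2+\beta}$, possibly with a logarithmic factor, and $\beta$ is the index. Degenerate minima cannot be avoided when $f$ depends on parameters, and one asks how large the index can be in a generic family with $l$ parameters.

For oscillatory integrals this question was raised by Arnold, who conjectured that the extremal critical points are nondegenerate cubic forms, see~\cite{Ar,AGV}. The case of Laplace integrals was studied by Vassiliev~\cite{Vas}. He expressed the index through the Newton diagram under a nondegeneracy assumption and classified the minima that occur generically for $l<16$. Estimates uniform in the parameters are more delicate. They were obtained for simple singularities by Duistermaat~\cite{Du}, for parabolic ones by Colin de Verdi\`ere~\cite{CdV}, and in two variables by Karpushkin~\cite{Ka}. In three variables the index is not upper semicontinuous, even for nonnegative functions, as Varchenko~\cite{Var} showed.

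The same question arises in Riemannian geometry. Molchanov~\cite{Mo} observed that the heat kernel $p_t(x,y)$ is, for small~$t$, essentially a Laplace integral with parameters $x$ and~$y$. Its order is $t^{-n/2}e^{-d(x,y)^2/4t}$ off the cut locus. On the cut locus the exponent $n/2$ may grow up to $n-1/2$, see~\cite{Hsu,BBN,NS}.

For generic metrics the possible exponents were found by Barilari, Boscain, Charlot, and Neel~\cite{BBCN} when $n\le5$ and the point~$x$ is fixed. Their proof uses the list of stable Lagrangian singularities, and it stops at $n=5$ because generic singularities acquire moduli beyond this dimension. In arbitrary dimension they showed that a unique minimizing geodesic with order of conjugacy~$s$ gives an exponent between $n/2+s/4$ and $n/2+s/2$. To our knowledge, the growth rate of the maximal generic index has not been determined either for families of functions or for metrics.

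In the present paper we solve both problems when the number of parameters is large. Let $r$ be the largest integer with $r(r+1)(r+5)/6\le l$. We prove that the maximal index in generic $l$-parameter families lies between $r/4$ and $r/4+1$ for every~$l$, and equals $r/4$ for $l\ge27666$ (Theorem~\ref{th1}). Thus it is asymptotic to $(6l)^{1/3}/4$, and for large~$l$ it is attained at positive definite quartic forms. The same numbers, with $l=2n$, give the excess of the heat kernel exponent over $n/2$ for generic metrics on any closed $n$-manifold (Theorem~\ref{th2}). The upper bounds are uniform, and in the exact range they hold without a logarithmic factor. For $l<27666$ we do not determine the exact value.

The proof is an induction on the corank by rescaling. Rescaling arguments of this kind go back to~\cite{Du,CdV}, and the particular scale we use is the one introduced by Fefferman and Phong~\cite{FP} for nonnegative functions. The new point is that the number of balls of each scale is governed by a single integer attached to the $4$-jet: the number of variables missing from the quartic part. The possible values of this integer are controlled by a count of codimensions, which takes the place of normal forms.

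Section~\ref{sec2} defines the index and recalls its relation to the heat kernel. The main theorems are stated in Section~\ref{sec3}. In Section~\ref{sec4} we stratify the $4$-jets of minima, and in Section~\ref{sec5} we prove the basic volume estimate. The upper bounds are completed in Section~\ref{sec6} by a transversality argument, and the extremal families and metrics are constructed in Section~\ref{sec7}. Section~\ref{sec8} contains examples, and Section~\ref{sec9} some open questions.

\section{The notion of singularity index}\label{sec2}

\subsection{Stable index and Laplace integrals}

All spaces of functions and of metrics carry the $C^\infty$ topology. The letters $C$ and $c$ without subscripts denote positive constants that may change from line to line.

\begin{definition}\label{stable}
A smooth function $f$ has \emph{stable index at most $\beta$} at a point $a\in\R^n$ if the following holds. For every closed ball $B$ centered at~$a$ in the domain of~$f$ there are a neighborhood $U\subset B$ of~$a$, a neighborhood $\cN$ of~$f$ in $C^\infty(B)$, and a constant~$C$ such that
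\[
 \vol\{x\in U: F(x)\le\e\}\le C\e^{n/2-\beta}
\]
for all $0<\e\le1$ and all \emph{nonnegative} $F\in\cN$.
\end{definition}

This property does not depend on the coordinates. It holds trivially if $f(a)>0$, and vacuously if $f$ takes negative values arbitrarily close to~$a$. So it is a condition only on nonnegative germs vanishing at~$a$.

\begin{lemma}\label{compact}
Let $X$ be a closed $n$-manifold with a smooth volume, $\Lambda$ a compact space, and $F\ge0$ a continuous function on $X\times\Lambda$. Assume that near every zero $(a,\lambda)$ all derivatives of~$F$ along~$X$ exist and are jointly continuous, and that $F(\cdot,\lambda)$ has stable index at most~$\beta$ at~$a$. Then
\[
 \int_Xe^{-\tau F(x,\lambda)}dx\le C\tau^{-n/2+\beta}\qquad(\tau\ge1,\ \lambda\in\Lambda).
\]
\end{lemma}

\begin{proof}
We may assume $\beta<n/2$. Cover the zero set by finitely many product neighborhoods on which the estimate of Definition~\ref{stable} holds. Outside them $F$ is bounded away from zero. Hence $\vol\{F(\cdot,\lambda)\le\e\}\le C\e^{n/2-\beta}$ for all $\lambda$ and all $\e>0$. The integral equals $\tau\int_0^\infty e^{-\tau\e}\vol\{F(\cdot,\lambda)\le\e\}\,d\e$.
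\end{proof}

Let $f\ge0$ be a germ with $f(0)=0$, and let $s$ be its \emph{corank}, the dimension of the kernel of the Hessian. By the splitting lemma there are coordinates $(w,k)\in\R^{n-s}\times\R^s$ in which
\begin{equation}\label{split}
 f=|w|^2+g(k),\qquad g(k)=q(k)+O(|k|^5),
\end{equation}
where $q$ is a quartic form. There is no cubic term because $g\ge0$. In particular $f\le|w|^2+C|k|^4$, and therefore the integral over any neighborhood of the origin satisfies
\begin{equation}\label{lower}
 \int e^{-\tau f}\ge c\,\tau^{-n/2+s/4}\qquad(\tau\ge1).
\end{equation}

\subsection{The heat kernel as a Laplace integral}\label{secheat}

Let $M$ be a closed connected Riemannian manifold of dimension $n\ge2$, with distance~$d$ and heat kernel $p_t$ of the equation $\partial_tu=\Delta u$. We use two known estimates, valid for $0<t\le1$.
\begin{itemize}
\item On every compact set of pairs $(x,y)$ with $y$ outside the cut locus of~$x$, the function $t^{n/2}e^{d(x,y)^2/4t}p_t(x,y)$ lies between two positive constants, see~\cite{Mo} and \cite[Theorem~1.1]{Lu}.
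\item For all $x,y$ one has $p_t(x,y)\le Ct^{-n+1/2}e^{-d(x,y)^2/4t}$, see \cite[Theorem~5.3.4]{Hsu}.
\end{itemize}
Following~\cite{Mo,BBN}, consider the normalized \emph{hinged energy}
\[
 h_{x,y}(z)=\tfrac12\bigl(d(x,z)^2+d(z,y)^2\bigr)-\tfrac14d(x,y)^2 .
\]
It is nonnegative, and it vanishes exactly at the midpoints of the minimizing geodesics from $x$ to~$y$. Let $\Gamma\subset M^3$ be the compact set of such triples $(x,y,z)$. A midpoint lies outside the cut loci of $x$ and~$y$. So there is $a>0$ such that the same is true whenever $h_{x,y}(z)\le a$. In the identity $p_t(x,y)=\int p_{t/2}(x,z)p_{t/2}(z,y)\,dz$, apply the first estimate where $h_{x,y}\le a$ and the second one elsewhere. This gives, for all $x,y$ and $0<t\le1$,
\begin{equation}\label{molch}
 c\,t^{-n}\!\!\int_{h_{x,y}\le a}\!\!e^{-h_{x,y}/t}\ \le\ e^{d(x,y)^2/4t}p_t(x,y)\ \le\ Ct^{-n}\!\int_Me^{-h_{x,y}/t}+C .
\end{equation}
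The corank of $h_{x,y}$ at a midpoint equals the \emph{order of conjugacy} of the corresponding geodesic, that is, the corank of the exponential map \cite[Theorem~24]{BBN}.

We shall also vary the metric. The condition that $z$ lies outside the cut locus of~$x$ is open jointly in $x$, $z$, and the metric. Where it holds, $d(x,z)^2$ is smooth, depends continuously on the metric together with all its derivatives, and is smooth in the parameters of a smooth family of metrics. This follows from the inverse function theorem for the exponential map, since a limit of minimizing geodesics is minimizing.

\section{Main theorems}\label{sec3}

Put
\[
 c_r=\binom{r+1}2+\binom{r+2}3=\frac{r(r+1)(r+5)}6,\qquad r(l)=\max\{r\ge0:c_r\le l\}.
\]
Thus $c_1,c_2,c_3,\ldots=2,7,16,30,50,\dots$, and $r(l)=(6l)^{1/3}+O(1)$. We call a number $\beta$ \emph{admissible for $l$} if
\[
 \beta>\frac{r(l)}4+1,\qquad\text{or}\qquad \beta=\frac{r(l)}4\ \text{ and }\ l\ge c_{53}=27666 .
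\]

Let $X$ and $\Lambda$ be closed manifolds of dimensions $n$ and~$l$. For a smooth function $F$ on $X\times\Lambda$ set
\[
 I(\tau,\lambda)=\int_X\exp\Bigl(-\tau\bigl(F(x,\lambda)-\min_XF(\cdot,\lambda)\bigr)\Bigr)dx .
\]

\begin{theorem}\label{th1}
{\rm(a)} For all $F$ in an open dense subset of $C^\infty(X\times\Lambda)$ and every $\beta$ admissible for~$l$,
\begin{equation}\label{est1}
 I(\tau,\lambda)\le C\tau^{-n/2+\beta}\qquad(\tau\ge1,\ \lambda\in\Lambda).
\end{equation}
Moreover, at every local minimum point $a$ of every $F(\cdot,\lambda)$, the function $F(\cdot,\lambda)-F(a,\lambda)$ has stable index at most~$\beta$.

{\rm(b)} If $n\ge r(l)$, then every $F$ in some nonempty open subset has a parameter value $\lambda$ with $I(\tau,\lambda)\ge c\,\tau^{-n/2+r(l)/4}$ for all $\tau\ge1$.
\end{theorem}

\begin{theorem}\label{th2}
Let $M$ be a closed connected manifold of dimension $n\ge2$, and put $l=2n$.

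{\rm(a)} For all metrics in an open dense set and every $\beta$ admissible for~$l$,
\begin{equation}\label{est2}
 p_t(x,y)\le Ct^{-n/2-\beta}e^{-d(x,y)^2/4t}\qquad(x,y\in M,\ 0<t\le1).
\end{equation}
Every minimizing geodesic of such a metric has order of conjugacy at most~$r(l)$.

{\rm(b)} Every metric in some nonempty open set has a minimizing geodesic with order of conjugacy~$r(l)$. Its endpoints satisfy
\[
 p_t(x,y)\ge c\,t^{-n/2-r(l)/4}e^{-d(x,y)^2/4t}\qquad(0<t\le1).
\]

If the initial point $x$ is fixed in advance, both assertions hold with $l=n$.
\end{theorem}

The constants depend on the family or the metric. Let $\beta_l$ be the infimum of those $\beta$ for which~\eqref{est1} holds on a dense set of families, where $n\ge r(l)$. Let $\gamma(M)$ be the infimum of the exponents $n/2+\beta$ for which~\eqref{est2} holds on a dense set of metrics.

\begin{corollary}\label{cor}
We have
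\[
 \frac{r(l)}4\le\beta_l\le\frac{r(l)}4+1,\qquad
 \frac{r(2n)}4\le\gamma(M)-\frac n2\le\frac{r(2n)}4+1 .
\]
The left inequalities are equalities for $l\ge27666$ and $n\ge13833$, respectively. In particular,
\[
 \beta_l=\frac{(6l)^{1/3}}4+O(1),\qquad \gamma(M)=\frac n2+\frac{(12n)^{1/3}}4+O(1).
\]
\end{corollary}

The lower bounds are attained at individual parameter values. So the corollary remains true if the constants in \eqref{est1} and~\eqref{est2} are allowed to depend on~$\lambda$ or on~$(x,y)$.

\section{Quartic types of minimum points}\label{sec4}

\subsection{The strata}

Let $J_n$ be the space of $4$-jets at $0\in\R^n$ of functions modulo constants. We write its elements as $f=f_1+f_2+f_3+f_4$ with $f_j$ homogeneous of degree~$j$. The group $\cG$ of $4$-jets of diffeomorphisms fixing the origin acts on~$J_n$.

Suppose that $f_1=0$, that $f_2$ is positive semidefinite with kernel~$K$, and that $f_3|_K=0$. Every minimum point has such a jet. For $e\in K$ and $w\in\R^n$,
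\[
 f\bigl(te+t^2w+O(t^3)\bigr)=t^4\bigl(f_2(w)+df_3(e)w+f_4(e)\bigr)+O(t^5).
\]
The linear form $df_3(e)$ vanishes on~$K$, so the coefficient of $t^4$ has a minimum over~$w$. Denote it by~$q(e)$. This is a quartic form on~$K$, and its description by curves shows that it is independent of coordinates. It is the form appearing in~\eqref{split}. Note that $q-f_4|_K$ depends only on $f_2$ and~$f_3$.

\begin{definition}
The \emph{vertex} of $q$ is the subspace $V=\{e\in K:\partial_eq=0\}$. The jet $f$ has \emph{type} $(s,v)$ if $\dim K=s$ and $\dim V=v$. The set of jets of this type is denoted by $S_{s,v}\subset J_n$. We write $\cA(f)$ for the set of all types $(s',v')$ such that $f$ lies in the closure of~$S_{s',v'}$.
\end{definition}

The sets $S_{s,v}$ are semialgebraic and invariant under $\cG$ and under multiplication by positive numbers. If $f$ has type $(s,v)$, then $(s,v)\in\cA(f)$, and $s'\le s$ for all $(s',v')\in\cA(f)$.

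\begin{lemma}\label{adj}
Let $f\in J_n$ have type $(s,v)$ and quartic form~$q$. For every polynomial $P$ on $\R^s$ of degree at most~$3$, the jet $q+P\in J_s$ satisfies $\cA(q+P)\subset\cA(f)$.
\end{lemma}

\begin{proof}
Let $q+P$ lie in the closure of $S_{s',v'}\subset J_s$. Then so does $t^4(q+P)(k/t)$ for $t>0$, and so does its limit $q$ as $t\to0$. Adding $|w|^2$ maps $S_{s',v'}\subset J_s$ into $S_{s',v'}\subset J_n$. Hence $|w|^2+q(k)$ lies in the closure of the latter set, and this jet is $\cG$-equivalent to~$f$.
\end{proof}

\subsection{Codimensions}

The equation $f_1=0$ imposes $n$ conditions, corank $s$ imposes $\binom{s+1}2$, and $f_3|_K=0$ imposes $\binom{s+2}3$. For fixed $f_2$ and~$f_3$ the map $f_4\mapsto q$ is an affine surjection onto the quartic forms on~$K$. A form with a $v$-dimensional vertex is given by the subspace $V\subset K$ and a form on~$K/V$. It follows that the codimension of $S_{s,v}$ in $J_n$ is at least $n+\kappa(s,v)$, where
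\[
 \kappa(s,v)=c_s+\binom{s+3}4-\binom{s-v+3}4-v(s-v),\qquad 0\le v\le s .
\]

\begin{lemma}\label{count}
Let $\kappa(s,v)\le l$ and $r=r(l)$. Then $s\le r$ and $s+v\le r+4$. If $r\ge53$, then either $(s,v)=(r,0)$ or $s+v<r$.
\end{lemma}

\begin{proof}
For $u=s-v\ge1$ we have
\[
 \kappa(s,v+1)-\kappa(s,v)=\binom{u+2}3-2u+s+1,
\]
which increases with~$u$. So $\kappa(s,v)$ is concave in~$v$. Its extreme values of~$v$ give
\[
 \kappa(s,0)=c_s,\qquad \kappa(s,s)=c_s+\binom{s+3}4=\frac{s^4+10s^3+35s^2+26s}{24}.
\]
Hence $\kappa(s,v)\ge c_s$, and $s\le r$.

The sequence $c_j$, extended by zero to $j<0$, is convex. So $\kappa(s,v)-c_{s+v-4}$ is concave in~$v$. It is nonnegative for $v=0$. For $v=s$ it is obviously nonnegative if $s\le2$, and for $s\ge3$ we have
\[
 24\bigl(\kappa(s,s)-c_{2s-4}\bigr)=s^2(s-11)^2+2(s-3)(5s+8)\ge0 .
\]
Thus $c_{s+v-4}\le l$, which gives $s+v\le r+4$.

Finally, let $v\ge1$ and $s+v\ge r\ge53$. Then $s\ge27$. The concave function $\kappa(s,v)-c_{s+v+1}$ is positive at both ends of the interval $1\le v\le s$, since
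\begin{align*}
 6\bigl(\kappa(s,1)-c_{s+2}\bigr)&=(s+1)(s^2-4s-36)>0,\\
 24\bigl(\kappa(s,s)-c_{2s+1}\bigr)&=s^2(s^2-22s-109)-134s-48\ge26s^2-134s-48>0 .
\end{align*}
So $l\ge\kappa(s,v)>c_{r+1}$, a contradiction.
\end{proof}

Denote by $Z_l\subset J_n$ the closure of the union of all $S_{s,v}$ with $\kappa(s,v)>l$. A semialgebraic set has the same dimension as its closure. Therefore $Z_l$ is a closed $\cG$-invariant set which is a finite union of submanifolds of codimension greater than $n+l$. All its elements have degenerate Hessian.

\section{Rescaling and induction on the corank}\label{sec5}

The following proposition is the main step of the proof.

\begin{proposition}\label{step}
Let $f\ge0$ be a germ with $f(0)=0$, of type $(s,v)$ and with quartic form~$q$. If $s=0$, then $f$ has stable index at most~$0$.

Let $s\ge1$, and let $\nu\ge0$ be different from $s+v$. Assume that every nonnegative germ $q+P$ at $0\in\R^s$, where $P$ is a nonzero polynomial of degree at most~$3$ with $P(0)=0$, has stable index at most $\nu/4$. Then $f$ has stable index at most $\max(\nu,s+v)/4$.
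\end{proposition}

\begin{proof}
\emph{Removing the nondegenerate variables.} Use the coordinates~\eqref{split} on a small product of balls. If $F\ge0$ is close to~$f$, then $F(\cdot,k)$ has a unique minimum point $w(k)$, which depends smoothly on~$k$. The function $G(k)=F(w(k),k)$ is nonnegative and close to~$g$, and
\[
 F(w,k)\ge G(k)+\tfrac12|w-w(k)|^2 .
\]
Hence $\vol\{F\le\e\}\le C\e^{(n-s)/2}\vol\{G\le\e\}$. This settles the case $s=0$ and reduces the proposition to the case $n=s$, $f=g$. From now on $G$ is any nonnegative function close to $g$ on a given ball $B\subset\R^s$. No constant below depends on~$G$.

\emph{The local models.} Let $\cP$ be the compact set of polynomials $P$ of degree at most~$3$ with $\max_{0\le j\le3}|\nabla^jP(0)|=1$. For each $P\in\cP$ the function $q+P$ has stable index at most $\nu/4$ at the origin, either by assumption or for one of the trivial reasons noted after Definition~\ref{stable}. Apply that definition with the closed unit ball~$B_1$. By compactness of~$\cP$ there are $N$, $\eta>0$, $0<\theta<1$, and $C$ such that
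\begin{equation}\label{model}
 \vol\{|y|\le\theta:H(y)\le\e\}\le C\e^{s/2-\nu/4}\qquad(0<\e\le1)
\end{equation}
whenever $H\ge0$ on $B_1$ and $\|H-q-P\|_{C^N(B_1)}<\eta$ for some $P\in\cP$.

\emph{The scale of a point.} Put
\[
 \delta(k)=\max_{0\le j\le3}|\nabla^jG(k)|^{1/(4-j)} .
\]
The $3$-jet of $g$ at the origin vanishes. So, if $U$ is a small ball about the origin and $G$ is close to~$g$, then $\delta(k)$ is as small as we wish on~$U$. In particular we assume $\delta(k)\le1$. For $k\in U$ with $\delta=\delta(k)>0$ consider the nonnegative function
\[
 H(y)=\delta^{-4}G(k+\delta y),\qquad y\in B_1 .
\]
Its cubic Taylor polynomial $P$ at the origin belongs to~$\cP$. The difference $H-q-P$ has zero $3$-jet at the origin. Its fourth derivative is $\nabla^4G(k+\delta y)-\nabla^4g(0)$, and its derivative of order $j\ge5$ is $\delta^{j-4}\nabla^jG(k+\delta y)$. Hence its $C^N$ norm is less than~$\eta$ when $U$ is small enough and $G$ is close enough to~$g$. Now~\eqref{model} gives
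\begin{equation}\label{ball}
 \vol\bigl(\{G\le\e\}\cap B(k,\theta\delta(k))\bigr)\le C\,\delta(k)^s\Bigl(\frac\e{\delta(k)^4}\Bigr)^{s/2-\nu/4}\qquad\text{if }\e\le\delta(k)^4 .
\end{equation}

\emph{Counting the balls of a given scale.} For $0<\delta\le2$ let $E_\delta=\{k\in U:\delta(k)\le\delta\}$. On this set $|\nabla^3G|\le\delta$. The map $T(k)=\nabla^3q(k)$ is linear. Its kernel is the vertex~$V$, because $T(e)=\nabla^3(\partial_eq)$ and $\partial_eq$ is a cubic form. Write $k=k_V+k_\perp$ according to $\R^s=V\oplus V^\perp$, and choose $b>0$ with $|T(k)|\ge2b|k_\perp|$. After shrinking $U$ and the neighborhood of~$g$, the map $\nabla^3G-T$ is $b$-Lipschitz on~$U$. For $k,k'\in E_\delta$ we obtain
\[
 2\delta\ge|\nabla^3G(k)-\nabla^3G(k')|\ge b\,|k_\perp-k'_\perp|-b\,|k_V-k'_V| .
\]
So the part of $E_\delta$ lying over a ball of radius $\delta$ in~$V$ has diameter at most~$C\delta$. Consequently $E_\delta$ can be covered by $C\delta^{-v}$ balls of radius $\theta\delta/4$. This has two consequences. First, $\vol E_\delta\le C\delta^{s-v}$. Second, $E_\delta\setminus E_{\delta/2}$ is covered by $C\delta^{-v}$ balls $B(k,\theta\delta(k))$ with centers in $E_\delta\setminus E_{\delta/2}$.

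\emph{Summation.} Put $\delta_i=2^i\e^{1/4}$. The ball $U$ is the union of $E_{\delta_0}$ and the sets $E_{\delta_i}\setminus E_{\delta_{i-1}}$ with $i\ge1$, $\delta_i\le2$. Estimate~\eqref{ball} applies at all points of the latter sets. Therefore
\[
 \vol\{k\in U:G(k)\le\e\}\le C\e^{(s-v)/4}+C\e^{s/2-\nu/4}\sum_{i\ge1,\ \delta_i\le2}\delta_i^{\,\nu-s-v}.
\]
If $\nu>s+v$, the sum is bounded and the right hand side is $O(\e^{s/2-\nu/4})$. If $\nu<s+v$, the sum is $O(\e^{(\nu-s-v)/4})$ and the right hand side is $O(\e^{s/2-(s+v)/4})$.
\end{proof}

\begin{corollary}\label{ind}
Let $f\ge0$ be a germ with $f(0)=0$.

{\rm(a)} If $s'+v'<\nu$ for all $(s',v')\in\cA(f)$, then $f$ has stable index at most $\nu/4$.

{\rm(b)} Let $r\ge1$ be an integer. If $s'+v'<r$ for all $(s',v')\in\cA(f)$ other than $(r,0)$, then $f$ has stable index at most $r/4$.
\end{corollary}

\begin{proof}
Let $f$ have type $(s,v)$, and let $q+P$ be a nonnegative germ as in Proposition~\ref{step}. The lowest order term of $P$ cannot have odd degree, so it is quadratic. Thus $q+P$ has corank less than~$s$. By Lemma~\ref{adj} we also have $\cA(q+P)\subset\cA(f)$. Assertion (a) now follows from Proposition~\ref{step} by induction on~$s$.

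In (b), if $s<r$, then $(r,0)\notin\cA(f)$, and we apply (a) with $\nu=r$. Otherwise $(s,v)=(r,0)$. The germs $q+P$ then have corank less than~$r$, so (a) applies to them with $\nu=r-\frac12$. Proposition~\ref{step} gives the bound $r/4$ for~$f$.
\end{proof}

If the jet of $f$ lies outside~$Z_l$, then $\kappa(s',v')\le l$ for all $(s',v')\in\cA(f)$. Combining Corollary~\ref{ind} with Lemma~\ref{count} we obtain the following.

\begin{corollary}\label{good}
Let $f\ge0$ be a germ with $f(0)=0$ whose $4$-jet does not belong to~$Z_l$. Then its corank is at most $r(l)$, and its stable index is at most $\beta$ for every $\beta$ admissible for~$l$.\qed
\end{corollary}

\section{Transversality and the upper bounds}\label{sec6}

The set $Z_l$ is invariant, so it defines a closed subset in the bundle of $4$-jets modulo constants over any $n$-manifold. Its codimension exceeds $n+l=\dim(X\times\Lambda)$. By Thom's transversality theorem, for an open dense set of families~$F$, no function $F(\cdot,\lambda)$ has a jet in~$Z_l$. Corollary~\ref{good} and Lemma~\ref{compact} then prove Theorem~\ref{th1}(a).

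For metrics we need the analogous statement for the hinged energy. Transversality theorems for the exponential map at a fixed point are due to Weinstein, Wall, and Janeczko and Mostowski~\cite{We,Wa,JM}. Since both endpoints vary in our case, we give a direct proof.

\begin{proposition}\label{trans}
For an open dense set of metrics on~$M$, the $4$-jet of $h_{x,y}$ at $z$ lies outside $Z_{2n}$ for all $(x,y,z)\in\Gamma$. If $x$ is fixed, the same holds with~$Z_n$.
\end{proposition}

\begin{proof}
For metrics close to a given one, the set $\Gamma$ stays in any prescribed neighborhood of its initial position. Openness follows from this, the compactness of~$\Gamma$, and the last paragraph of Section~\ref{secheat}.

To prove density fix a metric $g$ and a triple $(x,y,z)\in\Gamma$. If $x=y$, the Hessian of $h_{x,y}$ at $z$ is nondegenerate, and no perturbation is needed near this triple. Let $L=d(x,y)>0$. Introduce geodesic polar coordinates $(\rho,\omega)$ centered at~$x$ near the geodesic from $x$ to~$z$. Here $\omega\in\R^{n-1}$ is a local coordinate on the unit sphere, and $z=(L/2,0)$. Choose a function $\chi(\rho)$ supported in $(L/8,L/4)$ with integral~$1$. For a polynomial $\psi(\omega)$ let $\varphi=\chi(\rho)\psi(\omega)$, cut off outside a neighborhood of $\omega=0$.

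The support of $\varphi$ is at distance at least $3L/4$ from~$y$. So the variation $e^{2a\varphi}g$ of the metric does not change $d(\cdot,y)$ near~$z$. By the first variation formula, the derivative of $d(x,\cdot)$ at $a=0$ is the integral of $\varphi$ along the radial geodesic, which is $\psi(\omega)$. Hence the derivative of $h=h_{x,y}$ near~$z$ is $\rho\,\psi(\omega)$, modulo constants.

Infinitesimal changes of coordinates and shifts of the point~$z$ produce the variations $\xi h$, where $\xi$ is an arbitrary vector field. These include all multiples of~$\partial_\rho h$. At the point $z$ we have $\partial_\rho h=0$ and $\partial_\rho^2h=2$, so $(\partial_\rho h,\omega)$ is a coordinate system. Since $\rho\ne0$ at~$z$, every $4$-jet is the sum of a multiple of $\partial_\rho h$ and a term $\rho\,\psi(\omega)$ with $\deg\psi\le4$.

Let $\varphi_i$ correspond to a basis of these polynomials. Consider the metrics $g_a=\exp(2\sum a_i\varphi_i)\,g$ and their hinged energies~$h^a$. We have shown that, in a chart about~$z$, the map
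\begin{equation}\label{sub}
 (a,x,y,z,\sigma)\longmapsto\sigma\cdot j^4_zh^a_{x,y}\in J_n,\qquad\sigma\in\cG,
\end{equation}
is a submersion at the given triple for $a=0$, $\sigma={\rm id}$. The same is then true on a compact neighborhood of the triple.

Cover $\Gamma$ by finitely many neighborhoods of these two kinds and use all the corresponding functions $\varphi_i$ together. On each neighborhood of the second kind the map~\eqref{sub} is a submersion for $a$ in a small ball~$A$ and $\sigma$ in a neighborhood $W$ of the identity. The preimage of $Z_{2n}$ is a finite union of submanifolds of codimension greater than $3n=\dim M^3$. So its projection to $A\times W$ has measure zero. By the invariance of $Z_{2n}$ this projection has the form $A'\times W$, and thus $A'$ has measure zero. Therefore $g_a$ has the required property for almost all small~$a$.

If $x$ is fixed, the same argument applies with $M^2$ in place of~$M^3$.
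\end{proof}

For such a metric, Corollary~\ref{good} bounds the order of conjugacy. Together with Lemma~\ref{compact} it also gives $\int_Me^{-h_{x,y}/t}\le Ct^{n/2-\beta}$, uniformly in the endpoints. Substituting this in~\eqref{molch} proves Theorem~\ref{th2}(a).\qed

\section{Construction of extremal families and metrics}\label{sec7}

\subsection{Persistent minima}

Let $\fm$ be the ideal generated by $k_1,\dots,k_r$ in $\R[k]$. The algebra $\R[k]/\fm^4$ has dimension $1+r+c_r$.

\begin{lemma}\label{pers}
Let $O$ be a product of closed balls about the origin in the variables $w$ and $k\in\R^r$. Let $F(w,k,\lambda)$ be a smooth family on~$O$ with
\[
 F(w,k,0)=|w|^2+k_1^4+\dots+k_r^4 .
\]
Assume that the functions $1$, $k_i^3$, and $\partial_{\lambda_j}F(0,k,0)$ span $\R[k]/\fm^4$. Then for every sufficiently small closed ball $B$ about $\lambda=0$ there is an open neighborhood $\cN$ of $F$ in $C^\infty(O\times B)$ with the following property. For each $F'\in\cN$ there is $\lambda'\in B$ such that $F'(\cdot,\lambda')$ attains its minimum over $O$ at an interior point of corank~$r$.
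\end{lemma}

\begin{proof}
Put $G(k,\lambda)=\min_wF$. It is smooth for small~$\lambda$, with $G(k,0)=\sum k_i^4$ and $\partial_\lambda G(k,0)=\partial_\lambda F(0,k,0)$. Consider the map sending $(k,\lambda)$ to the collection of derivatives of $G(\cdot,\lambda)$ of orders $1,2,3$ at~$k$. It vanishes at the origin, and by assumption it is a submersion there. Hence the corresponding map for $G'=\min_wF'$ has a zero $(k',\lambda')$ near the origin. If $B$ and $\cN$ are small, the fourth derivatives of $G'$ in~$k$ are uniformly close to those of $\sum k_i^4$. Taylor's formula then gives $G'(k,\lambda')\ge G'(k',\lambda')$ for all~$k$. The Hessian of $G'(\cdot,\lambda')$ at $k'$ is zero, so the minimum point of $F'(\cdot,\lambda')$ over $k'$ has corank~$r$.
\end{proof}

To prove Theorem~\ref{th1}(b), let $r=r(l)$ and choose $c_r\le l$ polynomials $p_j(k)$ that complete $1,k_i^3$ to a basis of $\R[k]/\fm^4$. Take a family on $X\times\Lambda$ equal to $|w|^2+\sum k_i^4+\sum\lambda_jp_j(k)$ in a product of charts, such that $F(\cdot,0)$ is positive away from the origin. For small $\lambda$ and all nearby families, the global minima lie in the interior of~$O$. The lemma and~\eqref{lower} give the assertion.\qed

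\subsection{The model family on the sphere}

Let $l=n$ or $l=2n$, and $r=r(l)$. Then $1\le r\le n-1$. If $r(2n)=1$, the construction for $l=n$ serves for $l=2n$ as well, so in the case $l=2n$ we assume $r\ge2$.

Let $S$ be an $(n-1)$-sphere with local coordinates $\omega=(w,k)\in\R^{n-1-r}\times\R^r$. Choose $\psi\ge0$ on~$S$ that equals $|w|^2+\sum k_i^4$ near the origin and has no other zeros. For two diffeomorphisms $\sigma_1,\sigma_2$ from $S$ to the unit sphere in~$\R^n$ consider the family
\begin{equation}\label{F0}
 F_0(\omega,\lambda)=\psi(\omega)-\langle\lambda_1,\sigma_1(\omega)\rangle-\langle\lambda_2,\sigma_2(\omega)\rangle,\qquad\lambda_1,\lambda_2\in\R^n .
\end{equation}
In the case $l=n$ we keep $\lambda_1=0$.

\begin{lemma}\label{sigma}
The diffeomorphisms $\sigma_1,\sigma_2$ can be chosen so that $F_0$ satisfies the assumptions of Lemma~\ref{pers}.
\end{lemma}

\begin{proof}
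Any germ of an immersion of $\{w=0\}$ into the unit sphere extends to a germ of a diffeomorphism, and then to a diffeomorphism of spheres. So we may prescribe $\sigma_i(0,k)=\bigl(P_i,\sqrt{1-|P_i|^2}\bigr)$ for small~$k$, where
\[
 P_1=\bigl((1+k_1)k,\ p'_1,\dots,p'_{n-1-r}\bigr),\qquad P_2=\bigl(k,\ p_1,\dots,p_{n-1-r}\bigr),
\]
and $p_j,p'_j\in\fm^2$ are arbitrary. Modulo $\fm^4$ we have $|P_2|^2=|k|^2$ and $|P_1|^2=|k|^2+2k_1|k|^2$.

The functions $1,k_i^3$ and the components of $\sigma_2$ give the $2r+2$ independent elements $1$, $k_i^3$, $k_i$, $|k|^2$, together with the~$p_j$. To complete a basis we need $c_r-r-1$ further elements, which can be taken in~$\fm^2$. If $c_r\le n$, the $n-1-r$ polynomials $p_j$ suffice.

If $l=2n$, the components of $\sigma_1$ add the $r+1$ elements $k_1k_i$ and $k_1|k|^2$, together with the~$p'_j$. These $r+1$ elements are independent of the previous $2r+2$ because $r\ge2$. We need $c_r-2r-2\le2(n-1-r)$ further elements, and the polynomials $p_j,p'_j$ suffice.
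\end{proof}

\subsection{Realization by a metric}

We realize~\eqref{F0} on a twisted sphere, using a metric in the manner of Weinstein \cite[Appendix~C]{Be}. Individual hinged energies with prescribed singularities are constructed in~\cite{NS}. Here we must also prescribe the dependence on the endpoints.

Complete the cylinder $(0,2)\times S$, with coordinates $(\rho,\omega)$, by two points $x_0$ and $y_0$, using the charts $\rho\,\sigma_1(\omega)$ near $\rho=0$ and $(2-\rho)\,\sigma_2(\omega)$ near $\rho=2$. Denote the resulting closed manifold by~$N$. Give it a metric $g_0=d\rho^2+\mu_\rho$, where $\mu_\rho$ is a path of metrics on~$S$ such that $g_0$ is Euclidean near $x_0$ and $y_0$ in these charts. Then $d(x_0,\cdot)=\rho$ and $d(y_0,\cdot)=2-\rho$. All meridians are minimizing, so the cylinder does not meet the cut loci of $x_0$ and~$y_0$.

Take $\chi(\rho)$ with compact support in $(0,2)$ and integral~$1$, and put
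\[
 g_\e=e^{2\e\chi(\rho)\psi(\omega)}g_0 .
\]
Let $x$ and $y$ be the points with coordinates $\e\lambda_1$ and $\e\lambda_2$ in the two charts. Let $E=\frac12\bigl(d(x,\cdot)^2+d(y,\cdot)^2\bigr)$ for the metric~$g_\e$. At $\e=0$ we have $E=1+(\rho-1)^2$. So for small $\e$ and bounded~$\lambda$ all minimum points of $E$ lie in the collar $|\rho-1|<1/4$, and the minimum $R(\omega,\lambda,\e)$ of $E$ over $|\rho-1|\le1/4$ is smooth. It equals $1$ at $\e=0$. By the first variation formula, $\partial_\e R|_{\e=0}=F_0$. Hence
\[
 (R-1)/\e\longrightarrow F_0\quad\text{in }C^\infty\text{ as }\e\to0 .
\]

Take $O$, $B$, and $\cN$ as in Lemma~\ref{pers} for~$F_0$, with $B$ so small that for $\lambda\in B$ all global minima of $F_0(\cdot,\lambda)$ lie in the interior of~$O$. Put $O'=[3/4,5/4]\times O$. For a fixed small $\e>0$ the metric $g_\e$ has the following properties.
\begin{enumerate}
\item For $\lambda\in B$, all global minimum points of $E$ lie in the interior of~$O'$.
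\item For $\lambda\in B$, the set $O'$ does not meet the cut loci of $x$ and~$y$, and the family $(R-1)/\e$ on $O\times B$ belongs to~$\cN$.
\end{enumerate}
With $\e$ and the charts fixed, both properties persist under small changes of the metric. By Lemma~\ref{pers} they imply that some $h_{x,y}$ has a zero of corank~$r$.

It remains to transfer the metric to~$M$. Choose a small closed ball $D\subset N$ disjoint from the closed meridians through~$O$. We take $\e$ so small that the minimizing geodesics from $x$ and $y$ to a neighborhood of $O'$ also avoid~$D$. The complement of $y_0$ in $N$ is diffeomorphic to~$\R^n$, and hence so is the complement of the center of~$D$. Identify the latter with a chart of~$M$, sending $x_0$ to the prescribed initial point if there is one. By collapsing a neighborhood of the center inside~$D$ we obtain a smooth map $\pi:M\to N$ that is a diffeomorphism over a neighborhood of the closure of $N\setminus D$. Choose a metric $g$ on~$M$ with $g\ge\pi^*g_\e$ everywhere and $g=\pi^*g_\e$ over $N\setminus D$.

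The map $\pi$ does not increase distances. So the geodesics just mentioned lift to minimizing geodesics of~$M$, and the function $E$ of the metric~$g$ is at least the pullback of that of~$g_\e$, with equality near~$O'$. Thus $g$ has properties 1 and~2, and so does every nearby metric on~$M$. Each of these metrics has a minimizing geodesic with order of conjugacy~$r$. The lower bound for $p_t(x,y)$ follows from \eqref{lower} and~\eqref{molch}. Theorem~\ref{th2} is proved.\qed

\section{Examples and computations}\label{sec8}

\subsection{The role of adjacent types}

The type of a germ alone does not give the bound $(s+v)/4$ for its stable index. The form $|k|^4$ in $s$ variables has type $(s,0)$ and index~$s/4$. Its perturbations $(|k|^2-a^2)^2$ vanish on spheres, where they have type $(s-1,s-1)$ and index $(s-1)/2$. For $s\ge3$ this is larger than~$s/4$. So even for positive definite quartic forms the uniform estimate needs a genericity assumption.

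The form $k_1^2k_2^2$ has type $(2,0)$ and is adjacent to the type $(1,1)$. Its sublevel sets have volume of order $\e^{1/2}\log(1/\e)$. This shows that the inequalities in Corollary~\ref{ind} have to be strict.

\subsection{Small numbers of parameters}

Some restriction on $l$ in the exact formula is necessary. The minimum $k^6$ occurs in generic four-parameter families and has index $1/3$, whereas $r(4)/4=1/4$. This is the singularity $A_5$ found on minimizing geodesics in~\cite{BBCN}. Our particular threshold comes from the type $(26,26)$. We have $\kappa(26,26)=27378<c_{53}$, so the last assertion of Lemma~\ref{count} fails for $r=52$.

\subsection{Heat kernel exponents}

The table compares the excess of the exponent over $n/2$ for arbitrary and for generic metrics.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|c|c|}\hline
$n$&$r(2n)$&all metrics, $(n-1)/2$&generic metrics, $\gamma(M)-n/2$\\\hline
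$10^2$&$8$&$49.5$&between $2$ and $3$\\
$10^3$&$20$&$499.5$&between $5$ and $6$\\
$10^4$&$47$&$4999.5$&between $11.75$ and $12.75$\\
$10^5$&$104$&$49999.5$&$26$\\
$10^6$&$226$&$499999.5$&$56.5$\\\hline
\end{tabular}
\end{center}

\section{Final remarks and open questions}\label{sec9}

The threshold $27666$ reflects the fact that we use only $4$-jets. Along the vertex of the quartic form the proof allows the function to be constant. In a generic family it is not, and nonnegativity also imposes conditions on the terms of degree five that we have not counted. We expect that $\beta_l=r(l)/4$ holds from a much smaller value of $l$ on. What is the complete list of exceptions?

For large $l$ the best uniform exponent equals the best exponent at individual parameter values. In view of the example in~\cite{Var}, it is not clear whether this is so for every~$l$.

Corollary~\ref{good} concerns arbitrary nonnegative functions, and geometry enters the upper bound only through~\eqref{molch} and Proposition~\ref{trans}. An analogue of~\eqref{molch} is known for sub-Riemannian heat kernels away from the diagonal and from abnormal minimizers~\cite{BBN,NS}. It would be interesting to know for which distributions the exponent of Theorem~\ref{th2} is attained by an open set of metrics.

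\begin{thebibliography}{99}

\bibitem{Ar} V.\,I.~Arnold, Remarks on the stationary phase method and Coxeter numbers, Russian Math. Surveys 28:5 (1973), 19--48.

\bibitem{AGV} V.\,I.~Arnold, S.\,M.~Gusein-Zade, A.\,N.~Varchenko, Singularities of Differentiable Maps, Vol.~II, Birkh\"auser, 1988.

\bibitem{BBCN} D.~Barilari, U.~Boscain, G.~Charlot, R.\,W.~Neel, On the heat diffusion for generic Riemannian and sub-Riemannian structures, Int. Math. Res. Not. 2017, 4639--4672; arXiv:1310.0911.

\bibitem{BBN} D.~Barilari, U.~Boscain, R.\,W.~Neel, Small-time heat kernel asymptotics at the sub-Riemannian cut locus, J.~Differential Geom. 92 (2012), 373--416.

\bibitem{Be} A.\,L.~Besse, Manifolds All of Whose Geodesics Are Closed, Springer, 1978.

\bibitem{CdV} Y.~Colin de Verdi\`ere, Nombre de points entiers dans une famille homoth\'etique de domaines de $\R^n$, Ann. Sci. \'Ecole Norm. Sup. 10 (1977), 559--575.

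\bibitem{Du} J.\,J.~Duistermaat, Oscillatory integrals, Lagrange immersions and unfolding of singularities, Comm. Pure Appl. Math. 27 (1974), 207--281.

\bibitem{FP} C.~Fefferman, D.\,H.~Phong, On positivity of pseudo-differential operators, Proc. Nat. Acad. Sci. USA 75 (1978), 4673--4674.

\bibitem{Hsu} E.\,P.~Hsu, Stochastic Analysis on Manifolds, Grad. Stud. Math. 38, Amer. Math. Soc., 2002.

\bibitem{JM} S.~Janeczko, T.~Mostowski, Relative generic singularities of the exponential map, Compositio Math. 96 (1995), 345--370.

\bibitem{Ka} V.\,N.~Karpushkin, A theorem concerning uniform estimates of oscillatory integrals when the phase is a function of two variables, J.~Soviet Math. 35 (1986), 2809--2826.

\bibitem{Lu} M.~Ludewig, Strong short time asymptotics and convolution approximation of the heat kernel, Ann. Global Anal. Geom. 55 (2019), 371--394; arXiv:1607.05152.

\bibitem{Mo} S.\,A.~Molchanov, Diffusion processes and Riemannian geometry, Russian Math. Surveys 30:1 (1975), 1--63.

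\bibitem{NS} R.\,W.~Neel, L.~Sacchelli, Uniform, localized asymptotics for sub-Riemannian heat kernels, their logarithmic derivatives, and associated diffusion bridges, arXiv:2012.12888.

\bibitem{Var} A.\,N.~Varchenko, Newton polyhedra and estimation of oscillating integrals, Funct. Anal. Appl. 10 (1976), 175--196.

\bibitem{Vas} V.\,A.~Vassiliev, Asymptotic exponential integrals, Newton's diagram, and the classification of minimal points, Funct. Anal. Appl. 11 (1977), 163--172.

\bibitem{Wa} C.\,T.\,C.~Wall, Geometric properties of generic differentiable manifolds, in: Geometry and Topology, Lecture Notes in Math. 597, Springer, 1977, 707--774.

\bibitem{We} A.~Weinstein, The generic conjugate locus, in: Global Analysis, Proc. Sympos. Pure Math. 15, Amer. Math. Soc., 1970, 299--301.

\end{thebibliography}

\end{document}
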